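\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thrm]{Definition}
\newtheorem{exmpl}[thrm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\mX}{\mathcal{X}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mR}{\mathcal{R}}
\newcommand{\sg}[1]{\langle #1\rangle_{\exp}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\title{The Identity Problem for continuous semigroups\\ and the undecidability of controllability}
\author{Claude}
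\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\mX$ be a finite set of rational matrices, and consider the semigroup generated by the exponentials $\exp(tX)$ with $X\in\mX$ and $t>0$.
We prove that it is undecidable whether this semigroup contains the identity matrix, and whether it is a group.
The same construction shows that controllability of bilinear control systems is undecidable.
In nilpotent groups the Group Problem is solved by Lie brackets and convex geometry, in both discrete and continuous time.
We prove that no such solution exists for \emph{actions} of nilpotent groups:
small-time local controllability of single-input polynomial systems is $\Pi^0_2$-complete, already for nilpotent systems of fixed dimension and degree.
We also construct a locally controllable system that loses this property under perturbations of arbitrarily high order.
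This gives a negative answer to Agrachev's question from 1999 on recognizing local controllability in finitely many differentiations.
\end{abstract}

\section{Introduction}\label{sec:intro}

\paragraph*{Algorithmic problems in discrete and continuous semigroups.}
Two basic questions about a finitely generated matrix semigroup are whether it contains the identity matrix and whether it is a group.
They are known as the \emph{Identity Problem} and the \emph{Group Problem}~\cite{CK}.
Both are undecidable in $\SL(4,\Z)$~\cite{BP}, and both can be solved in polynomial time for commuting invertible matrices~\cite{Babai}.
Dong~\cite{Dong} extended the polynomial bound to unitriangular groups of nilpotency class at most ten.
His method is to take logarithms and to study the convex cones spanned by the terms of the Baker-Campbell-Hausdorff formula.
Shafrir~\cite{Shafrir} and Bodart, Ciobanu and Metcalfe~\cite{BCM} removed the restriction on the class.
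Bodart and Dong~\cite{BD} then proved decidability for all virtually solvable matrix groups over the algebraic numbers.

This paper asks how far Lie brackets and convex geometry can go.
Dong's criterion does not change when a generator $\exp(X)$ is replaced by $\exp(tX)$ with $t>0$, so the natural setting for the question is the following.

\begin{defn}
Let $\mX$ be a finite set of rational $n\times n$ matrices.
The \emph{continuous semigroup} $\sg{\mX}$ is the set of all products
$\exp(t_1X_1)\cdots\exp(t_\nu X_\nu)$ with $\nu\geq1$, $X_i\in\mX$ and real $t_i>0$.
\end{defn}

We consider two decision problems with input $\mX$.
\begin{enumerate}[noitemsep,label=(\roman*)]
\item \textit{(Continuous Identity Problem)} Does $\sg{\mX}$ contain $I$?
\item \textit{(Continuous Group Problem)} Is $\sg{\mX}$ a group?
\end{enumerate}
Ouaknine, Pouly, Sousa-Pinto and Worrell~\cite{OPSW} proved that membership of a given matrix in a continuous semigroup is undecidable in general, and decidable for commuting generators.
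As in the discrete case, this does not settle (i) or (ii).
The undecidability proof of~\cite{BP} does not carry over either.
It stores words in discrete free groups, whereas a continuous semigroup has non-empty interior in the Lie group that it generates.

\paragraph*{Controllability, nilpotent systems, and related work.}
The continuous Group Problem has been studied since the 1970s under the name of \emph{controllability}.

\begin{defn}
A \emph{bilinear system} is a differential equation
\begin{equation}\label{eq:bil}
\dot x=\Big(A+\sum\nolimits_j u_j(t)B_j\Big)x,\qquad x\in\R^n,
\end{equation}
where the controls $u_j$ are real and piecewise constant.
Its \emph{transition semigroup} is generated by the matrices $\exp(t(A+\sum_j u_jB_j))$ with $t>0$ and $u_j\in\R$.
The system is \emph{controllable} if this semigroup is transitive on $\R^n\setminus\{0\}$.
\end{defn}

Exact criteria for a continuous semigroup to be a group are known in compact groups~\cite{JS}, and in simply connected nilpotent~\cite{HHL} and solvable~\cite{Lawson} groups.
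The nilpotent criterion says that the cone spanned by $\mX$ becomes a linear space modulo commutators; this is also the test performed by Dong's algorithm.
For semisimple groups there are sufficient conditions, notably those of Jurdjevic and Kupka~\cite{JK}.
Sontag~\cite{Sontag} showed that controllability is \textbf{NP}-hard for subsystems of bilinear systems.

Nilpotent groups are also central to the local theory, where one studies the orbit of a point instead of the semigroup itself.

\begin{defn}\label{def:stlc}
Let $f_0,f_1$ be polynomial vector fields on $\R^n$ with $f_0(0)=0$, and consider
\begin{equation}\label{eq:aff}
\dot x=f_0(x)+u(t)f_1(x),\qquad x(0)=0,
\end{equation}
with measurable controls $|u|\leq1$.
Let $\mR(T)$ be the set of values $x(T)$.
The system is \emph{small-time locally controllable} (STLC) if $\mR(T)$ is a neighbourhood of $0$ for every $T>0$.
It is \emph{triangular} if the coordinates can be ordered so that each component of $f_0$ and $f_1$ depends only on earlier coordinates.
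\end{defn}

A triangular system is the action of a group of unitriangular matrices on one of its orbits (Section~\ref{sec:prelim}).
For such a system, STLC is a local form of the Group Problem: it asks whether short products of the semigroup already cover a neighbourhood in the orbit of the group.

Sussmann's sufficient condition for STLC~\cite{Sussmann} is proved by symmetrizing in a free nilpotent group, much as Dong symmetrizes the Baker-Campbell-Hausdorff terms.
Many further necessary or sufficient conditions have been found; see~\cite{BM} and its references.
Kawski showed that the number of switches may have to grow as $T\to0$~\cite{Kawski88}, and that deciding STLC is \textbf{NP}-hard~\cite{Kawski90}.
Agrachev~\cite{Agrachev} asked whether local controllability can be recognized in finitely many differentiations.
That is, does every analytic STLC system have an order $\ell$ such that all systems with the same Taylor polynomials of order $\ell$ are STLC?
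Jafarpour~\cite{Jafarpour} proved that it does when $\mR(T)$ contains a ball of radius polynomial in $T$.

\paragraph*{Main contribution.}
We show that the continuous Identity and Group Problems, bilinear controllability and STLC are all undecidable, and we answer Agrachev's question in the negative.
To the best of our knowledge, each of these questions was open.
Thus the criterion for nilpotent groups has no algorithmic counterpart once a single extra generator is allowed, or once the group is replaced by one of its orbits.

Both proofs start from Hilbert's tenth problem.
In the first, commuting matrices translate a function $\varphi$ that is non-negative exactly when a Diophantine equation has no solution.
One more generator, of rank one, either preserves the cone of non-negative functions or has an inverse in the semigroup.
Detecting integers with the sine function is an idea of Richardson~\cite{Richardson} and Wang~\cite{Wang}, and rotations serve a similar purpose in~\cite{OPSW}.
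Invariant cones and rotations inside a copy of $\SL(2,\R)$ are classical tools in this subject, see~\cite{JK}.

A nilpotent group contains no rotations, so the second proof needs another source of integers.
We obtain them as areas swept out along a small square, and we charge a cost for leaving the square.
As in Kawski's examples, the last coordinate of the system records a competition between a cost and a gain.
The main step is an estimate showing that the gain never pays for imitating an integer solution that does not exist.

\section{Main results}\label{sec:main}

\begin{thrm}\label{thm:global}
The following problems are undecidable for rational input matrices:
\begin{enumerate}[nosep,label=(\roman*)]
\item the continuous Identity Problem;
\item the continuous Group Problem;
\item whether the bilinear system~\eqref{eq:bil} is controllable;
\item whether the transition semigroup of~\eqref{eq:bil} is $\SL(n,\R)$.
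\end{enumerate}
They remain undecidable when the size and the number of the matrices are bounded by absolute constants, all the matrices have trace zero, and all but one of them commute with each other.
In (iii) and (iv) one may take $A$ of rank one.
\end{thrm}

Let $W_0,W_1,\ldots$ be a standard enumeration of the recursively enumerable subsets of $\N$.

\begin{thrm}\label{thm:local}
Deciding whether a system~\eqref{eq:aff} with rational coefficients is STLC is $\Pi^0_2$-complete.
Moreover, there is a family of triangular systems $\Sigma_e$ of fixed dimension and degree, whose coefficients are integer polynomials in $e$, such that for every $e\in\N$,
\[
\Sigma_e\text{ is STLC}\iff W_e\text{ is infinite}.
\]
\end{thrm}

In particular, neither the STLC systems nor the other ones can be recursively enumerated.
So no effective list of sufficient conditions is complete, and neither is any effective list of obstructions.

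\begin{cor}\label{cor:semialg}
For some $n$ and $D$, the STLC systems on $\R^n$ of degree at most $D$ do not form a semialgebraic set.
\end{cor}

\begin{thrm}\label{thm:jets}
There is a triangular STLC system~\eqref{eq:aff} with integer coefficients, and with two coordinates $r$ and $z$, that has the following properties.
\begin{enumerate}[nosep,label=(\roman*)]
\item For every integer $\ell\geq1$, replacing $f_0$ by $f_0+r^{2\ell}\,\partial/\partial z$ gives a system that is not STLC.
\item For all small $T>0$, the set $\mR(T)$ does not contain the ball of radius $2^{-1/(2T)}$ around $0$.
\end{enumerate}
\end{thrm}

Part (i) answers Agrachev's question.
By Lemma~\ref{lem:normal}, Theorems~\ref{thm:local} and~\ref{thm:jets} also hold if the system may only switch between the two vector fields $f_0\pm f_1$.
We prove Theorem~\ref{thm:global} in Section~\ref{sec:global}, and the other results in Section~\ref{sec:local}.

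\section{Preliminaries}\label{sec:prelim}

\paragraph*{Diophantine equations.}
We use two consequences of the theorem of Davis, Putnam, Robinson and Matiyasevich.
Lagrange's four-square theorem allows us to state them with integer unknowns.

\begin{thrm}[\cite{Mat}]\label{thm:dprm}
\begin{enumerate}[nosep,label=(\roman*)]
\item There is $U\in\Z[e,y_1,\ldots,y_k]$ such that, for every $e\in\N$, the first coordinates of the integer zeros of $U(e,\cdot)$ form the set $W_e$.
\item There is an integer polynomial whose integer zeros project, on the first two coordinates, onto $\{(a,2^a)\mid a\in\N\}$.
\end{enumerate}
\end{thrm}

The set $\{e\mid W_e\neq\emptyset\}$ is undecidable, and $\{e\mid W_e\text{ is infinite}\}$ is $\Pi^0_2$-complete~\cite{Soare}.

Throughout, $Q\in\Z[y_1,\ldots,y_k]$ has degree at most $d$, where $d\geq1$.
We write $\|Q\|$ for one plus the sum of the absolute values of its coefficients, and put
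$Q^h(y_0,\ldots,y_k)\coloneqq y_0^d\,Q(y_1/y_0,\ldots,y_k/y_0)$.
If all coordinates of $y$ and $y'$ have absolute value at most $\rho\geq1$, the mean value theorem gives
\begin{equation}\label{eq:lip}
|Q(y)-Q(y')|\leq d\,\|Q\|\,\rho^{d-1}\max\nolimits_j|y_j-y'_j|.
\end{equation}
The same bound holds for $Q^h$.

\paragraph*{Lie algebras of vector fields.}
We write $e^{tX}$ for the flow of a vector field $X$.

\begin{thrm}[Krener~\cite{Krener}]\label{thm:krener}
Let $\mathcal F$ be a family of smooth vector fields on an $n$-dimensional manifold.
Suppose that the Lie algebra generated by $\mathcal F$ spans the tangent space at $p$.
Then for every $T>0$ there are $X_1,\ldots,X_n\in\mathcal F$ such that the map $t\mapsto e^{t_1X_1}\circ\cdots\circ e^{t_nX_n}(p)$ has rank $n$ at some point of $(0,T)^n$.
\end{thrm}

For a triangular system, give each coordinate in turn a positive integer weight that exceeds the weighted degree of the corresponding components of $f_0$ and $f_1$.
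As derivations, $f_0$ and $f_1$ then strictly lower the weighted degree.
Hence they act by strictly triangular matrices on the polynomials of weighted degree at most $D$.
If $D$ is at least the largest weight, this action is faithful, so $f_0$ and $f_1$ generate a nilpotent Lie algebra.
Identifying a point of $\R^n$ with evaluation at that point, their flows become one-parameter groups of unitriangular matrices acting on the dual space.

\paragraph*{Transvections.}
A \emph{root subgroup} of $\SL(V)$ is a group $\{I+tN\mid t\in\R\}$, where $N$ has rank one and $N^2=0$.

\begin{thrm}[McLaughlin~\cite{McL}]\label{thm:mcl}
Let $V$ be a real vector space of finite dimension at least two.
An irreducible subgroup of $\SL(V)$ generated by root subgroups is either $\SL(V)$ or the symplectic group of a non-degenerate alternating form on $V$.
\end{thrm}

\section{Proof of Theorem~\ref{thm:global}}\label{sec:global}

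Let $V$ be a finite-dimensional space of real functions on $\R^{k+1}$ that is stable under the translations $(\tau_pf)(y)\coloneqq f(y+p)$.
Let $\varphi\in V$ be non-zero with $\varphi(0)=0$.
Define operators on $V$ by
\[
Nf\coloneqq f(0)\,\varphi,\qquad N_p\coloneqq\tau_pN\tau_{-p},\qquad\text{so that}\quad N_pf=f(-p)\,\tau_p\varphi .
\]
Each $N_p$ has rank one and square zero, so $\exp(tN_p)=I+tN_p$.

\begin{lem}\label{lem:six}
If $ts\,\varphi(p)\varphi(-p)=-1$, then $\big((I+tN)(I+sN_p)\big)^6=I$.
\end{lem}
\begin{proof}
The map $f\mapsto(f(0),f(-p))$ sends $\varphi$ to $(0,\varphi(-p))$ and $\tau_p\varphi$ to $(\varphi(p),0)$.
Hence $V$ is the direct sum of its kernel and the plane with basis $(\varphi,\tau_p\varphi)$.
Both $N$ and $N_p$ vanish on the kernel.
On the plane, the product has the matrix
\[
\begin{pmatrix}1&t\varphi(p)\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\s\varphi(-p)&1\end{pmatrix}.
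\]
This matrix has determinant one and trace one, so it has order six.
\end{proof}

The idea of the reduction is easiest to see in discrete time.

\begin{exmpl}\label{ex:discrete}
Let $\varphi(y)=y_0^2\big((y_0^2-1)^2+Q(y_0y_1,\ldots,y_0y_k)^2\big)+y_0$, and let $V$ consist of all polynomials of degree at most $\deg\varphi$.
In the monomial basis, the translations by the unit vectors and their inverses are commuting unitriangular integer matrices.
Consider the semigroup generated by them and by $I+N$.

If $Q$ has no integer zero, then $\varphi\geq y_0^2+y_0\geq0$ on $\Z^{k+1}$.
Every generator then preserves non-negativity on $\Z^{k+1}$.
But $(I+N)^{-1}$ sends $1$ to $1-\varphi$, which is negative where $y_0=1$.
So the semigroup is not a group.
If $Q(n)=0$, put $p=(1,n)$.
Then $\varphi(p)=1$ and $\varphi(-p)=-1$, so Lemma~\ref{lem:six} writes $(I+N)^{-1}$ as a product of generators, and the semigroup is a group.

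Thus the discrete Group Problem becomes undecidable when a single transvection is added to a commuting instance of the problem solved in~\cite{Dong}.
\end{exmpl}

In continuous time we need a function that is non-negative at all \emph{real} points.
With $|y|$ the Euclidean norm of $y=(y_0,\ldots,y_k)$, define
\begin{gather*}
D(y)\coloneqq Q^h(y)^2+\sum_{j=0}^k\sin^2y_j,\qquad
K(y)\coloneqq9d^2\|Q\|^2(3+|y|^2)^{2d},\\
\varphi(y)\coloneqq y_0^2\,\big(K(y)D(y)+(y_0-3)(y_0-4)\big).
\end{gather*}
Clearly $\varphi(0)=0$ and
\begin{equation}\label{eq:lower}
\varphi(y)\geq y_0^2(y_0-3)(y_0-4).
\end{equation}

\begin{lem}\label{lem:phi}
If $Q$ has no integer zero, then $\varphi\geq0$ on $\R^{k+1}$.
Otherwise there is $p\in\R^{k+1}$ with $\varphi(p)<0<\varphi(-p)$.
\end{lem}
\begin{proof}
If $Q(n)=0$, take $p=\pi\cdot(1,n)$.
Then $D(\pm p)=0$, and the signs follow from $3<\pi<4$.

Conversely, suppose $\varphi(y)<0$.
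Then $3<y_0<4$ and $K(y)D(y)<1/4$.
Let $n_j$ be an integer nearest to $y_j/\pi$, so that $n_0=1$.
We have $|y_j-\pi n_j|\leq\frac\pi2|\sin y_j|\leq2\sqrt{D(y)}$.
The coordinates of $y$ and $\pi n$ are bounded by $\rho=3+|y|^2$.
By~\eqref{eq:lip},
\[
\pi^d|Q(n_1,\ldots,n_k)|=|Q^h(\pi n)|\leq\big(1+2d\|Q\|\rho^{d-1}\big)\sqrt{D(y)}\leq\sqrt{K(y)D(y)}<\tfrac12 .
\]
Since $Q(n_1,\ldots,n_k)$ is an integer, it is zero.
\end{proof}

From now on, $V$ is the real span of the partial derivatives of $\varphi$ of all orders, including $\varphi$ itself.
The function $\varphi$ is a rational linear combination of the linearly independent functions
\[
y^\alpha,\qquad y^\alpha\cos2y_j,\qquad y^\alpha\sin2y_j\qquad(|\alpha|\leq6d+2,\ 0\leq j\leq k).
\]
Their rational span is stable under differentiation.
So $\dim V$ is bounded in terms of $k$ and $d$, and we can compute a basis of $V$ in which $N$ and $B_j\coloneqq\partial/\partial y_j$ are rational matrices.
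The $B_j$ commute.
Their eigenvalues lie in $\{0,\pm2i\}$, so they have trace zero.

By Taylor's formula, $\exp(\sum_jp_jB_j)=\tau_p$.
The translates of $\varphi$ span $V$, because a linear form that kills them also kills all derivatives of $\varphi$.
Some translate is non-zero at the origin, so $\dim V\geq2$.

Let $J=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$, and put
\[
\mX\coloneqq\{N,\pm B_0,\ldots,\pm B_k\},\qquad
\mX'\coloneqq\{N\oplus(-J),\ (\pm B_0)\oplus J,\ldots,(\pm B_k)\oplus J\}.
\]
A product in $\sg{\mX'}$ is the identity exactly when its first block is the identity and the total time spent on $N$ equals the total time spent on the $\pm B_j$.
Let $\mS$ be the transition semigroup of~\eqref{eq:bil} with $A=N$.

\begin{prop}\label{prop:no}
Suppose that $Q$ has no integer zero.
Then $\sg{\mX}$ is not a group, $\mS$ is not transitive on $V\setminus\{0\}$, and $I\notin\sg{\mX'}$.
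\end{prop}
\begin{proof}
Let $\mC$ be the closed cone of non-negative functions in $V$.
By Lemma~\ref{lem:phi}, it contains $\varphi$ and not $-\varphi$.
It is preserved by all $\tau_p$ and $N_p$, hence by $\sg{\mX}$.
By the Lie product formula it is also preserved by $\mS$, so $\mS$ is not transitive.
If $f$ is a translate of $\varphi$ with $f(0)>0$, then $\exp(-tN)f=f-tf(0)\varphi\notin\mC$ for large $t$.
So $\sg{\mX}$ is not a group.

Suppose that a product in $\sg{\mX'}$ equals $I$.
It must spend a positive time on $N$.
Moving the translations in its first block to the left gives
\[
\tau_b\,(I+t_1N_{p^{(1)}})\cdots(I+t_\nu N_{p^{(\nu)}})=I,\qquad\nu\geq1,\quad t_i>0 .
\]
Write $p=p^{(1)}$, choose a translate $f$ of $\varphi$ with $f(-p)>0$, and let $c=t_1f(-p)>0$.
Apply the equation to $f$ and expand the product.
All terms lie in $\mC$, so $\tau_{-b}f\geq f+c\,\tau_p\varphi$.
Evaluating this at $y+b,y+2b,\ldots,y+Lb$ and summing, we get
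\[
f(y)\geq c\sum_{i=1}^L\varphi(y+p+ib)\qquad\text{for all }y\text{ and }L.
\]
Choose $y$ so that $y_0+p_0=5$ if $b_0\geq0$, and $y_0+p_0=-1$ otherwise.
By~\eqref{eq:lower}, every summand is at least $20$.
Letting $L\to\infty$ gives a contradiction.
\end{proof}

\begin{prop}\label{prop:yes}
Suppose that $Q$ has an integer zero.
Then $\sg{\mX}=\mS=\SL(V)$ and $I\in\sg{\mX'}$.
\end{prop}
\begin{proof}
Take $p$ as in Lemma~\ref{lem:phi}.
For each $t>0$ there is $s>0$ with $ts\,\varphi(p)\varphi(-p)=-1$, and Lemma~\ref{lem:six} gives
\begin{equation}\label{eq:word}
\big(\exp(tN)\,\tau_p\exp(sN)\,\tau_{-p}\big)^6=I .
\end{equation}
This product spends time $12\sum_j|p_j|$ on the $\pm B_j$, and time more than $6t$ on $N$.
Take $t$ large, and append $\exp(t'B_0)\exp(-t'B_0)$ for a suitable $t'>0$ to make the two times equal.
This shows $I\in\sg{\mX'}$.

All translations lie in $\sg{\mX}$, and by~\eqref{eq:word} so does $\exp(-tN)$ for every $t>0$.
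Hence $\sg{\mX}$ is a subgroup of $\SL(V)$.
It contains the group $H$ generated by the root subgroups $\{I+tN_b\mid t\in\R\}$, $b\in\R^{k+1}$.

We claim that $H$ is transitive on $V\setminus\{0\}$.
Let $f\neq0$.
Since $f$ is analytic, the set of $b$ with $f(-b)\neq0$ is dense.
The corresponding translates $\tau_b\varphi$ therefore span $V$, and so do the vectors $N_bf$.
By the inverse function theorem, $Hf$ is a neighbourhood of $f$.
Thus all orbits are open in the connected set $V\setminus\{0\}$, which proves the claim.

In particular $H$ is irreducible, so Theorem~\ref{thm:mcl} applies.
Suppose that $H$ preserves a non-degenerate alternating form $\omega$.
Then $N_bf=c(b)\,\omega(\tau_b\varphi,f)\,\tau_b\varphi$ for some $c(b)\neq0$.
The function $c$ is continuous, so it has constant sign.
Computing $NN_b\varphi$ in two ways gives
\[
\varphi(b)\varphi(-b)=-c(0)c(b)\,\omega(\varphi,\tau_b\varphi)^2\leq0 .
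\]
For $b=(1,0,\ldots,0)$ this contradicts~\eqref{eq:lower}.
Hence $H=\sg{\mX}=\SL(V)$.

Finally, $\mS\subseteq\SL(V)$ contains $\exp(tN)$ for $t>0$.
Its closure contains $\tau_b=\lim_{t\downarrow0}\exp(tN+\sum_jb_jB_j)$, so $\mS$ is dense in $\SL(V)$.
The Lie algebra generated by $N$ and the $B_j$ is normalized by $\sg{\mX}=\SL(V)$, so it is the whole simple Lie algebra $\mathfrak{sl}(V)$.
By Theorem~\ref{thm:krener}, $\mS$ contains a non-empty open set $O$.
For every $g\in\SL(V)$, the open set $gO^{-1}$ meets $\mS$, and so $g\in\mS O\subseteq\mS$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
Apply Propositions~\ref{prop:no} and~\ref{prop:yes} to $Q=U(e,\cdot)$ from Theorem~\ref{thm:dprm}(i), with $d=\deg U$.
Each of the four resulting instances is positive exactly when $W_e\neq\emptyset$.
The size and the number of the matrices are bounded independently of $e$.
\end{proof}

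\section{Proof of Theorems~\ref{thm:local} and~\ref{thm:jets}}\label{sec:local}

We associate with $Q$ a triangular system $\Sigma(Q)$, which is STLC exactly when $Q$ has integer zeros with arbitrarily large first coordinate.
We first explain where the integers come from.

\begin{exmpl}\label{ex:square}
Let a point $(c,s)$ move in the plane, and let $\dot a=s\dot c$.
Suppose that $c$ changes only when $s\in\{0,\eps\}$, and that $s$ changes only when $c\in\{0,\eps\}$.
One circuit
\[
(0,0)\to(0,\eps)\to(\eps,\eps)\to(\eps,0)\to(0,0)
\]
increases $a$ by $\eps^2$, and the reverse circuit decreases it by $\eps^2$.
So $a/\eps^2$ can be used as an integer counter.
For small $\eps$, even a large integer is reached by a small motion.
\end{exmpl}

There are three obstacles to turning this into a proof.
\begin{enumerate}[nosep,wide,label=(\roman*)]
\item We have one input but many variables, and we must move each variable while the others stay exactly in place (Proposition~\ref{prop:driver}).
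\item The rules of Example~\ref{ex:square} cannot be imposed; we can only charge for breaking them.
Moreover, $\eps$ is itself a variable, which starts at zero.
We must show that breaking the rules does not pay (Proposition~\ref{prop:sound}).
\item A solution of $Q$ must yield a full neighbourhood of the origin, and not only a gain in one direction (Proposition~\ref{prop:complete}).
\end{enumerate}

The input acts through a chain of four integrators:
\begin{equation}\label{eq:chain}
\dot x_1=x_2,\qquad\dot x_2=x_3,\qquad\dot x_3=x_4,\qquad\dot x_4=u .
\end{equation}

\begin{prop}\label{prop:driver}
For every $m$ there are $h_1,\ldots,h_m\in\Z[x_1,\ldots,x_4]$, vanishing at $0$, with the following property.
For every $i$ and every $b>0$, there are continuous functions $u_\Delta\colon[0,b]\to\R$, $\Delta\in\R$, such that:
\begin{enumerate}[nosep,label=(\roman*)]
\item $u_0=0$, and $u_\Delta$ depends continuously on $\Delta$ in the uniform norm;
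\item $u_\Delta$ steers~\eqref{eq:chain} from $0$ to $0$;
\item along this trajectory, $h_j(x)$ vanishes identically for $j\neq i$, and $\int_0^bh_i(x)\,dt=\Delta$.
\end{enumerate}
\end{prop}

Take $m=2k+3$ and $\mu=2d+3$.
The coordinates of $\Sigma(Q)$ are, in this order,
\[
x_4,x_3,x_2,x_1,\qquad(\xi_1,\ldots,\xi_m)=(\eps,r,q,c_1,s_1,\ldots,c_k,s_k),\qquad a_1,\ldots,a_k,\qquad z .
\]
Its equations are~\eqref{eq:chain} together with
\begin{equation}\label{eq:system}
\dot\xi_i=h_i(x),\qquad\dot a_j=s_j\dot c_j,\qquad\dot z=E+q^2R,
\end{equation}
where
\begin{align*}
E&\coloneqq\sum_{j=1}^k\Big(\big(s_j(s_j-\eps)\dot c_j\big)^2+\big(c_j(c_j-\eps)\dot s_j\big)^2+(s_j\dot\eps)^2+(a_j\dot\eps)^2\Big),\\
R&\coloneqq\sum_{j=1}^ks_j^2+Q^h(\eps^2,a_1,\ldots,a_k)^2+(ra_1-\eps^2)^2-\eps^{2\mu}.
\end{align*}
On the right-hand sides, $\dot\eps$, $\dot c_j$ and $\dot s_j$ stand for the corresponding polynomials $h_i(x)$.
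Thus $\Sigma(Q)$ is a triangular system~\eqref{eq:aff} on $\R^{3k+8}$, with integer coefficients and $f_1=\partial/\partial x_4$.

The term $E$ is the cost of breaking the rules.
The term $R$ is negative only if the counters $a_j/\eps^2$ nearly solve $Q$ and the first counter is close to $1/r$.
The variable $q$ switches $R$ on and off.
Since $r$ stays small in a short time, only solutions with a large first coordinate can be used.

\begin{prop}\label{prop:sound}
There is $T_0>0$, depending on $Q$ and $d$, with the following property.
Consider a trajectory of $\Sigma(Q)$ on $[0,T]$ with $T\leq T_0$, and a continuous function $\Theta\geq0$ on $[0,T]$ such that
\[
z(T)+\int_0^T\Theta\,dt<0 .
\]
Then there are an integer zero $n$ of $Q$ and a time $t\in[0,T]$ at which
\begin{equation}\label{eq:sound}
|r\,n_1|\geq\tfrac12\qquad\text{and}\qquad\Theta\cdot\max\nolimits_j|n_j|<2 .
\end{equation}
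\end{prop}

\begin{prop}\label{prop:complete}
If $Q$ has integer zeros $n$ with $|n_1|$ arbitrarily large, then $\Sigma(Q)$ is STLC.
This remains true if the bound $|u|\leq1$ is replaced by any smaller positive bound.
\end{prop}

\subsection{Proof of Proposition~\ref{prop:driver}}

For an integer $\kappa\geq1$, let
\[
F_\kappa\coloneqq\kappa^2x_1^2x_4-3\kappa(\kappa-1)x_1x_2x_3+(\kappa-1)(2\kappa-1)x_2^3 .
\]
For a smooth positive function $g$, the chain rule gives
\begin{equation}\label{eq:third}
F_\kappa(g,g',g'',g''')=\kappa^3g^{3-1/\kappa}\,\big(g^{1/\kappa}\big)''' .
\end{equation}
Put $\kappa_i=i+4$ and $h_i\coloneqq x_1\prod_{j\neq i}F_{\kappa_j}^2$.
This polynomial is homogeneous of odd degree $6m-5$.

Fix $i$ and $b$, and let $\theta(t)=t(b-t)$.
For $\lambda\in\R$, the function $x_1=\lambda\theta^{\kappa_i}$ and its first three derivatives vanish at $0$ and at $b$.
So it defines a trajectory of~\eqref{eq:chain} from $0$ to $0$, with control $\lambda(\theta^{\kappa_i})''''$.

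Let $\lambda\neq0$.
By~\eqref{eq:third} and homogeneity, $F_{\kappa_j}$ vanishes identically on this trajectory if and only if $\theta^{\kappa_i/\kappa_j}$ is a polynomial of degree at most two on $(0,b)$.
Such a polynomial vanishes at $0$ and at $b$, so it is a multiple of $\theta$.
This happens exactly when $j=i$.

Hence $h_j(x)$ vanishes identically for $j\neq i$, while $h_i(x)$ is a non-zero polynomial in $t$ whose values on $[0,b]$ are zero or have the sign of $\lambda$.
Therefore $\int_0^bh_i(x)\,dt=C\lambda^{6m-5}$ for a constant $C>0$.
It remains to take $\lambda=(\Delta/C)^{1/(6m-5)}$. \qed

\subsection{Proof of Proposition~\ref{prop:sound}}

We use a function that is constant when the rules of Example~\ref{ex:square} are followed, and that measures how far a counter is from the integers.
Write $\chi(y)\coloneqq\exp(2\pi iy)$, so that
\begin{equation}\label{eq:chi}
4\dist(y,\Z)\leq|\chi(y)-1|\leq2\pi\dist(y,\Z).
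\end{equation}
Define
\[
\Gamma(C,S,Y)\coloneqq\chi(Y)\big(1+S(\chi(-C)-1)\big)-1 .
\]
At times when $\eps\neq0$, put $\Gamma_j\coloneqq\Gamma(c_j/\eps,\,s_j/\eps,\,a_j/\eps^2)$.

\begin{lem}\label{lem:calib}
Consider a trajectory on $[0,T]$ all of whose coordinates stay in $[-1,1]$.
At every time when $\eps\neq0$, and for every $j$,
\[
\eps^4|\Gamma_j|\leq126\Big(T\int_0^TE\,dt\Big)^{1/2}.
\]
\end{lem}
\begin{proof}
Omit the index $j$, and write $C=c/\eps$, $S=s/\eps$, $Y=a/\eps^2$ and $G=\eps^4\Gamma(C,S,Y)$.
Since $\dot a=s\dot c$, wherever $\eps\neq0$ we have
\begin{equation}\label{eq:Gdot}
\dot G=\eps^3\Big((\Gamma_C+S\Gamma_Y)\,\dot c+\Gamma_S\,\dot s+(4\Gamma-C\Gamma_C-S\Gamma_S-2Y\Gamma_Y)\,\dot\eps\Big),
\end{equation}
where subscripts denote partial derivatives.
A direct computation gives
\[
\Gamma_C+S\Gamma_Y=2\pi i\,\chi(Y)\,S(1-S)\big(1-\chi(-C)\big),\qquad
\Gamma_S=\chi(Y)\big(\chi(-C)-1\big).
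\]
As $\dist(C,\Z)\leq2|C(C-1)|$, it follows that
\[
|\eps^3(\Gamma_C+S\Gamma_Y)|\leq4\pi|s(s-\eps)|,\qquad|\eps^3\Gamma_S|\leq4\pi|c(c-\eps)| .
\]
For the last term of~\eqref{eq:Gdot} we use
\[
|\Gamma|\leq2\pi|Y|+2|S|,\qquad|\Gamma_C|\leq2\pi|S|,\qquad|\Gamma_S|\leq2,\qquad|\Gamma_Y|\leq2\pi(1+2|S|).
\]
Since $|\eps|,|c|,|s|\leq1$, these give
\[
\big|\eps^3(4\Gamma-C\Gamma_C-S\Gamma_S-2Y\Gamma_Y)\big|\leq20\pi|a|+(10+2\pi)|s| .
\]
Altogether,
\[
|\dot G|\leq63\big(|s(s-\eps)\dot c|+|c(c-\eps)\dot s|+|s\dot\eps|+|a\dot\eps|\big)\leq126\sqrt E .
\]

Now let $\eps(t)\neq0$, and let $t_0<t$ be the last earlier time at which $\eps$ vanishes.
It exists because $\eps(0)=0$.
Since $|G|\leq2\eps^4+2|\eps|^3$, the function $G$ tends to $0$ at $t_0$.
Integrate over $(t_0,t]$ and apply the Cauchy-Schwarz inequality.
\end{proof}

We now prove the proposition.
Let $\delta=(2^{d+1}d\|Q\|)^{-1}\leq1/4$.
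Choose $T_0$ so small that $126\cdot2^\mu T_0\leq1$, and that all coordinates of all trajectories stay in $[-\delta,\delta]$ up to time $T_0$.

By hypothesis, $\int_0^TE\,dt+\int_0^T(q^2R+\Theta)\,dt<0$.
So the set $Z$ of times at which $q^2R+\Theta<0$ is non-empty.
On $Z$ we have $-\eps^{2\mu}\leq R<0$, and hence $\eps\neq0$.
Let $\eta=\sup_Z|\eps|$.
Then $q^2R+\Theta\geq-\eta^{2\mu}$ on all of $[0,T]$, and therefore
\[
\int_0^TE\,dt\leq T\eta^{2\mu}.
\]
Fix a time $t\in Z$ with $|\eps(t)|\geq\eta/2$.
All quantities below are evaluated at $t$.

By Lemma~\ref{lem:calib}, $\eps^4|\Gamma_j|\leq126\,T\eta^\mu\leq|\eps|^\mu$, that is, $|\Gamma_j|\leq|\eps|^{2d-1}$.
Put $Y_j=a_j/\eps^2$.
Since $R<0$, each of the squares in $R$ is less than $\eps^{2\mu}$.
This gives
\begin{equation}\label{eq:near}
|s_j/\eps|\leq|\eps|^{2d+2},\qquad|Q(Y)|\leq|\eps|^3,\qquad|rY_1-1|\leq|\eps|^{2d+1}.
\end{equation}
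Consequently $|\chi(Y_j)-1|\leq|\Gamma_j|+2|s_j/\eps|\leq3|\eps|^{2d-1}$.
By~\eqref{eq:chi}, there are integers $n_j$ with
\[
|Y_j-n_j|\leq|\eps|^{2d-1}.
\]
Both $|Y_j|$ and $|n_j|$ are at most $2\eps^{-2}$.
By~\eqref{eq:lip} and~\eqref{eq:near},
\[
|Q(n)|\leq|\eps|^3+d\|Q\|(2\eps^{-2})^{d-1}|\eps|^{2d-1}=|\eps|^3+2^{d-1}d\|Q\|\,|\eps|<1 .
\]
Hence $Q(n)=0$.
Next, $|rn_1-1|\leq|\eps|^{2d+1}+|\eps|^{2d-1}<1/2$.
Finally, $t\in Z$ gives $\Theta<-q^2R\leq\eps^2$, so $\Theta\cdot\max_j|n_j|<2$. \qed

\subsection{Proof of Proposition~\ref{prop:complete}}

Fix $T>0$ and a positive bound on the control.
Starting from a state with $x=0$, Proposition~\ref{prop:driver} lets us change one chosen variable $\xi_i$ by $\Delta$ in any prescribed time.
The other variables $\xi_j$ stay constant throughout, and $x$ returns to $0$.
We call this a \emph{move}.
Once its duration is fixed, a move respects the bound on the control for all small $\Delta$.

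A \emph{loop} is a trajectory of duration $T/3$ that starts at the origin and ends with all coordinates other than $z$ equal to zero.
Its \emph{value} is the final value of $z$.

\textbf{Step 1: every sufficiently small negative number is the value of a loop.}
Let $n$ be an integer zero of $Q$ with $n_1\neq0$, and let $\eps_0,q_0>0$.
Perform the following moves.
\begin{enumerate}[nosep,label=(\alph*)]
\item Move $r$ to $1/n_1$, and then move $\eps$ to $\eps_0$.
\item For each $j$, take $(c_j,s_j)$ around the square of Example~\ref{ex:square} $|n_j|$ times, in the direction that gives $a_j=n_j\eps_0^2$.
\item Move $q$ to $q_0$ and back to $0$.
\item Undo the moves of (b) and (a) in reverse order.
\end{enumerate}
Give each of the two moves of $r$ the duration $T/12$, and divide the remaining time equally among the other moves.
First choose $n$ with $|n_1|$ large, and then choose $\eps_0$ small.
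All moves then respect the bound on the control, for all small $q_0$.

We have $E=0$ throughout.
Indeed, $\eps$ moves only when all $s_j$ and $a_j$ are zero, $c_j$ moves only when $s_j\in\{0,\eps\}$, and $s_j$ moves only when $c_j\in\{0,\eps\}$.
Outside (c) we have $q=0$, and during (c) we have $R=-\eps_0^{2\mu}$.
So the value of the loop is $-\eps_0^{2\mu}\int q^2\,dt$.
This number is negative, depends continuously on $q_0$, and tends to $0$ with $q_0$.
The intermediate value theorem finishes the step.

\textbf{Step 2: every sufficiently small non-negative number is the value of a loop.}
Move $s_1$ to a small $\sigma>0$, move $q$ to $q_0$ and back, and move $s_1$ back to $0$.
Here $E=0$, and $R=\sigma^2$ while $q\neq0$.
The value is $\sigma^2\int q^2\,dt$, and we let $q_0\geq0$ vary as before.

\textbf{Step 3: every point $P$ close to the origin lies in $\mR(T)$.}
The linear system~\eqref{eq:chain} can be steered from $0$ to the $x$-part of $P$ in time $T/3$, by a control that depends linearly on that part.
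Run all of $\Sigma(Q)$ backwards from $P$ with this control.
We arrive at a point $P'=(0,\xi',a',z')$, and $P'\to0$ as $P\to0$.

Next, from the origin we reach a point $(0,\xi',a',z'')$ in time $T/3$ by a fixed number of moves of equal duration.
For each $j$, one circuit of a square of side $|a'_j|^{1/2}$ sets $a_j=a'_j$.
We then move $c_j$ while $s_j=0$, then $s_j$, and finally $\eps$, $r$ and $q$.
These moves do not change $a_j$.
As $P\to0$, all the controls tend to $0$ uniformly, and so $z''\to0$.

If $P$ is close enough to the origin, Steps~1 and~2 give a loop of value $z'-z''$.
The coordinate $z$ does not occur on the right-hand side of~\eqref{eq:system}.
So this loop, followed by the moves just described, ends at $P'$, and the first control then leads to $P$. \qed

\subsection{Full proofs of the theorems}

\begin{prop}\label{prop:iff}
The system $\Sigma(Q)$ is STLC if and only if $Q$ has integer zeros $n$ with $|n_1|$ arbitrarily large.
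\end{prop}
\begin{proof}
One direction is Proposition~\ref{prop:complete}.
For the other, suppose that $|n_1|\leq L$ for all integer zeros, where $L\geq1$.
If $T$ is small, then $|r|<1/(2L)$ along all trajectories on $[0,T]$, so~\eqref{eq:sound} cannot hold.
Proposition~\ref{prop:sound} with $\Theta=0$ shows that $z\geq0$ on $\mR(T)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local} and Corollary~\ref{cor:semialg}]
Let $\Sigma_e\coloneqq\Sigma(U(e,\cdot))$, with $U$ as in Theorem~\ref{thm:dprm}(i) and $d=\deg U$.
Its coefficients are integer polynomials in $e$.
By Proposition~\ref{prop:iff}, it is STLC exactly when $W_e$ is infinite.
Hence the problem is $\Pi^0_2$-hard.
Membership in $\Pi^0_2$ is proved in Appendix~\ref{app}.

Suppose that the STLC systems of this dimension and degree formed a semialgebraic set.
Then the real numbers $e$ for which $\Sigma_e$ is STLC would form a finite union of points and intervals.
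This is impossible, since $W_e$ is finite for infinitely many $e$ and infinite for infinitely many $e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:jets}]
Let $Q$ be the polynomial of Theorem~\ref{thm:dprm}(ii).
By Proposition~\ref{prop:complete}, $\Sigma(Q)$ is STLC.
Every integer zero of $Q$ satisfies $n_1\geq0$ and $n_2=2^{n_1}$.
So~\eqref{eq:sound} implies
\begin{equation}\label{eq:flat}
r\neq0\qquad\text{and}\qquad\Theta<2^{1-1/(2|r|)} .
\end{equation}

(i) The perturbation replaces $z(T)$ by $z(T)+\int_0^Tr^{2\ell}\,dt$, and leaves the other coordinates unchanged.
Take $\Theta=r^{2\ell}$.
For all small $r\neq0$ we have $r^{2\ell}\geq2^{1-1/(2|r|)}$, so~\eqref{eq:flat} cannot hold when $T$ is small.
By Proposition~\ref{prop:sound}, the perturbed system reaches no point with $z<0$ in such a time $T$.

(ii) For small $T$ we have $|\dot r|\leq1$, and hence $|r|\leq T$.
Then~\eqref{eq:flat} cannot hold for the constant function $\Theta=2^{1-1/(2T)}$.
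So $z\geq-2T\cdot2^{-1/(2T)}$ on $\mR(T)$, which proves (ii) once $T<1/2$.
\end{proof}

\section{Open problems for fewer inputs and small dimension}\label{sec:open}

Theorem~\ref{thm:local} needs only one input, but Theorem~\ref{thm:global} needs several.
We do not know whether controllability of $\dot x=(A+uB)x$ is decidable.
With a single matrix $B$, the function $\varphi$ of Section~\ref{sec:global} would depend on one variable only.
Deciding its sign is then an instance of the continuous non-negativity problem studied in~\cite{BDJB}.

The dimensions in our results come from a universal Diophantine equation, and we have not tried to reduce them.
It would be interesting to find the least dimension in which each problem is undecidable, and the least dimension in which Agrachev's question has a negative answer.

\appendix
\section{The upper bound in Theorem~\ref{thm:local}}\label{app}

The following characterization is known~\cite{Sussmann,Grasse}.
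We include a proof of the form that we need.

\begin{lem}\label{lem:normal}
The system~\eqref{eq:aff} is STLC if and only if the following holds for every $T>0$.
There are $X_1,\ldots,X_\nu\in\{f_0+f_1,f_0-f_1\}$ and $t^*\in(0,\infty)^\nu$ with $\sum_it^*_i<T$, such that the map
\[
\Phi(t)\coloneqq e^{t_\nu X_\nu}\circ\cdots\circ e^{t_1X_1}(0)
\]
is defined near $t^*$, vanishes at $t^*$, and has rank $n$ at $t^*$.
\end{lem}
\begin{proof}
If the condition holds, the values of $\Phi$ near $t^*$ cover a neighbourhood of $0$.
They lie in $\mR(T)$, since we can first wait at the origin.

Conversely, suppose that the system is STLC.
By Nagano's theorem~\cite{Nagano}, all trajectories stay in an immersed submanifold whose dimension is the rank at $0$ of the Lie algebra generated by $f_0$ and $f_1$.
So this rank is $n$.
Apply Theorem~\ref{thm:krener} to the fields $-(f_0\pm f_1)$.
We obtain $Y_1,\ldots,Y_n\in\{f_0\pm f_1\}$ such that
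\[
p(s)\coloneqq e^{-s_1Y_1}\circ\cdots\circ e^{-s_nY_n}(0)
\]
is a local diffeomorphism at some $s^0\in(0,\infty)^n$.
We may take $s^0$ so small that $\sum_is^0_i<T/2$ and $p(s^0)\in\mR(T/2)$.

Piecewise constant controls with values $\pm1$ are weak-$*$ dense among all controls, and the endpoint of~\eqref{eq:aff} is weak-$*$ continuous in the control.
So one such control, of duration $T/2$, ends at $p(s^*)$ for some $s^*$ as close to $s^0$ as we wish.
Follow it by the flows of $Y_1,\ldots,Y_n$ for the times $s^*_1,\ldots,s^*_n$.
This returns to $0$ in total time less than $T$.

Put $\Psi(s,y)=e^{s_nY_n}\circ\cdots\circ e^{s_1Y_1}(y)$.
Differentiating $\Psi(s,p(s))=0$ gives $\partial_s\Psi=-\partial_y\Psi\cdot Dp$, which is invertible at $s^*$.
So the last $n$ times already give rank $n$.
\end{proof}

For a given rational $T$, the condition of Lemma~\ref{lem:normal} is semi-decidable.
Indeed, by the implicit function theorem we may assume that all but $n$ of the times $t^*_i$ are rational, and that the remaining ones form a non-degenerate zero of a map between open subsets of $\R^n$.
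The flows of rational polynomial vector fields, and their derivatives, are computable on their domains, and these domains are effectively open.
A non-degenerate zero can therefore be certified by the Newton-Kantorovich theorem on a small rational box.
We enumerate all sequences $X_1,\ldots,X_\nu$, all rational data and all precisions until a certificate is found.

Thus STLC says that for every rational $T>0$ there exists a finite certificate.
This is a $\Pi^0_2$ condition.

\end{document}
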